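\documentclass[a4paper, reqno]{amsart}

\usepackage{enumitem}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\K}{\mathbf{k}}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\isom}{\cong}
\newcommand{\Ltens}{\otimes^{\mathbf{L}}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}
\DeclareMathOperator{\m}{mod}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\gldim}{gl.dim}
\DeclareMathOperator{\repdim}{rep.dim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
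\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Periodicity and finiteness for $n$-cluster tilting subcategories]{Periodicity and finiteness for algebras with $n$-cluster tilting subcategories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a self-injective algebra whose simple modules have bounded Betti numbers is twisted periodic. This applies to every self-injective algebra with an $n$-cluster tilting module, $n\geq 2$. For an arbitrary finite-dimensional algebra $\La$ we show that an $n$-cluster tilting subcategory of $\m\La$ has an additive generator if and only if the representation dimension of $\La$ is at most $n+1$. We also show that the endomorphism algebras of any two $n$-cluster tilting $\La$-modules are separably equivalent at the level of derived categories.
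\end{abstract}

\section*{Introduction}

In Iyama's higher Auslander--Reiten theory \cite{IYA2,IYA4}, the role of the module category of an algebra $\La$ is played by an \emph{$n$-cluster tilting subcategory} $\cC\subseteq\m\La$. When $\cC=\add(M)$, the module $M$ is an \emph{$n$-cluster tilting module} and its endomorphism algebra is a higher Auslander algebra. For $n=1$ we have $\cC=\m\La$, and such an $M$ exists exactly when $\La$ is representation-finite.

For $n\geq2$, most of what is known about the algebras carrying such a subcategory comes from classifications within special families. For instance, Vaso \cite{VAS} treats radical square zero bound quiver algebras. In that family the subcategory always has an additive generator, it is unique unless the quiver is an oriented cycle, and the only non-semisimple self-injective examples are Nakayama algebras, which are periodic. In this article we ask how much of this holds for arbitrary algebras. This leads to three questions which go back to \cite{IYA4,IYA1,EH}. Is a self-injective algebra with an $n$-cluster tilting module periodic in some sense? When does an $n$-cluster tilting subcategory have an additive generator? How are two $n$-cluster tilting modules related?

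We start with the first question. Erdmann and Holm \cite{EH} showed that over a self-injective algebra with an $n$-cluster tilting module all Betti numbers are bounded. This fails without self-injectivity \cite{MV}. We show that boundedness alone forces the algebra to be periodic up to an automorphism.

\begin{thmA}[Theorem \ref{thm:periodic}]
Let $\La$ be a connected non-semisimple self-injective algebra with radical $J$, and assume that $\La/J$ is separable. If the Betti numbers of $\La/J$ do not tend to infinity, then $\La$ is twisted periodic. In particular, if $\La$ admits an $n$-cluster tilting module for some $n\geq2$, then $\La$ is twisted periodic and all simple $\La$-modules are periodic.
\end{thmA}

That bounded resolutions are periodic is a theorem of Alperin \cite{ALP} and Eisenbud \cite{EIS} for group algebras. Over a finite field it follows by counting modules. Green, Snashall and Solberg \cite{GSS} obtained twisted periodicity under the assumption that the simple modules are already periodic, and Chan, Darp\"o, Iyama and Marczinzik \cite{CDIM} obtained it from boundedness for trivial extension algebras. By a recent example of Enomoto \cite{ENO}, the automorphism in the first assertion of Theorem A cannot be omitted. Our proof replaces counting by the fact that stably invertible bimodules deform only through automorphisms. This idea comes from Rouquier's work on outer automorphism groups \cite{ROU1}.

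The second question was raised in \cite[Section 2.5]{IYA1}. Reformulations in terms of purity are given in \cite{EN,FN}. Auslander \cite{AUS} proved that $\La$ is representation-finite if and only if its representation dimension $\repdim\La$ is at most two. We prove the analogue of this for every $n$.

\begin{thmB}[Theorem \ref{thm:finite}]
Let $\cC\subseteq\m\La$ be an $n$-cluster tilting subcategory. Then $\cC$ has an additive generator if and only if $\repdim\La\leq n+1$.
\end{thmB}

The necessity of the bound, and its sufficiency for $n=2$, are due to Iyama \cite{IYA4}. The condition in Theorem B does not mention $\cC$, and this has the following consequences.

\begin{thmC}[Corollary \ref{cor:classes}]
Every $n$-cluster tilting subcategory of $\m\La$ has an additive generator if $\La$ admits one $m$-cluster tilting module with $m\leq n$, if $n$ is at least the Loewy length of $\La$, if $\La$ is monomial and $n\geq3$, or if $\La$ is special biserial and $n\geq2$.
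\end{thmC}

Regarding the third question, Iyama \cite{IYA4} proved that for $2$-cluster tilting modules $M$ and $N$ the bimodule $\Hom_\La(M,N)$ is tilting. He conjectured that $\End_\La(M)$ and $\End_\La(N)$ are derived equivalent for all $n$. The method behind Theorem B gives a weaker relation without any extra hypothesis.

\begin{thmD}[Theorem \ref{thm:separable}]
Let $M$ and $N$ be $n$-cluster tilting $\La$-modules, and set $\Ga=\End_\La(M)$ and $\Ga'=\End_\La(N)$. Then the bimodule $\Hom_\La(M,N)$ generates the bounded derived category on each side. Moreover, the identity functor of each of $\Db(\Ga)$ and $\Db(\Ga')$ is a direct summand of a triangle functor that factors through the other.
\end{thmD}

These results do not settle everything. We do not decide whether an $n$-cluster tilting subcategory can exist for $2\leq n<\repdim\La-1$. We also do not claim that the algebras in Theorem D are derived equivalent, or that they have the same number of simple modules.

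The paper is organized as follows. Section \ref{sec:prelim} fixes notation and recalls known facts. Section \ref{sec:necessary} derives the conditions that an $n$-cluster tilting module imposes on a self-injective algebra. Section \ref{sec:sufficient} gives a sufficient condition for the existence of an additive generator. Section \ref{sec:main} contains the main results and some applications.

\section{Preliminaries and notation}\label{sec:prelim}

Let $\K$ be a field and $D=\Hom_\K(-,\K)$. Algebras and modules are finite-dimensional over $\K$, and modules are right modules unless we say otherwise. For an algebra $\La$ we write $J$ for its radical, $\Db(\La)$ for the bounded derived category of $\m\La$, and $\Omega$ and $\Omega^{-1}$ for the minimal syzygy and cosyzygy. We identify $\La$-bimodules with modules over $\La^e=\La^{\op}\otimes_\K\La$. The smallest thick subcategory containing an object $X$ is denoted by $\thick(X)$. The standard truncations of complexes are denoted by $t_{\leq i}$.

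A functorially finite subcategory $\cC\subseteq\m\La$ is \emph{$n$-cluster tilting} if, for every module $X$, each of the conditions
\[
\Ext^i_\La(X,\cC)=0 \text{ for } 0<i<n,\qquad\qquad \Ext^i_\La(\cC,X)=0 \text{ for } 0<i<n
\]
is equivalent to $X\in\cC$. Such a subcategory contains $\La$ and $D\La$. From now on $n\geq2$.

\begin{proposition}[\cite{IYA2,IYA4}]\label{prop:iyama}
Let $\cC\subseteq\m\La$ be an $n$-cluster tilting subcategory.
\begin{enumerate}[label=(\alph*)]
\item Every module $Y$ has an exact sequence $0\to C_{n-1}\to\cdots\to C_0\to Y\to0$ with all $C_j\in\cC$, which stays exact under $\Hom_\La(C,-)$ for all $C\in\cC$.
\item The functor $\tau_n=\tau\Omega^{n-1}$ induces a bijection from the isomorphism classes of indecomposable nonprojective modules in $\cC$ to those of the indecomposable noninjective modules in $\cC$.
\item If $\cC=\add(M)$, then $\gldim\End_\La(M)\leq n+1$.
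\end{enumerate}
\end{proposition}

We call a sequence as in (a) a \emph{$\cC$-resolution} of $Y$. The \emph{representation dimension} $\repdim\La$ is the least global dimension of $\End_\La(M)$, where $M$ runs through the modules with $\La\oplus D\La\in\add(M)$. The next lemma is due to Auslander \cite{AUS}.

\begin{lemma}\label{lem:auslander}
If $\repdim\La\leq n+1$, then there is a module $M$ such that every module $X$ has an exact sequence $0\to M_{n-1}\to\cdots\to M_0\to X\to0$ with all $M_j\in\add(M)$.
\end{lemma}

\begin{proof}
Let $M$ attain the representation dimension. An injective copresentation of $X$ shows that $\Hom_\La(M,X)$ is a second syzygy over $\End_\La(M)$. So it has a projective resolution of length at most $n-1$. This resolution is obtained by applying $\Hom_\La(M,-)$ to a complex of the required form, and that complex is exact because $\La\in\add(M)$.
\end{proof}

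The $i$-th \emph{Betti number} of a module $X$ is $\beta_i(X)=\dim_\K(\Omega^iX/(\Omega^iX)J)$. Thus $\beta_i(X)\leq\dim_\K\Omega^iX\leq\beta_i(X)\dim_\K\La$. A module $X$ is \emph{periodic} if $\Omega^pX\isom X$ for some $p\geq1$. For $\alpha\in\Aut(\La)$ we write $X_\alpha$ for the module $X$ with its right action twisted by $\alpha$.

\begin{definition}
An algebra $\La$ is \emph{twisted periodic} if $\Omega^p_{\La^e}(\La)\isom\La_\alpha$ as bimodules for some $p\geq1$ and some $\alpha\in\Aut(\La)$. It is \emph{periodic} if one can take $\alpha=\mathrm{id}$.
\end{definition}

If $\La$ is self-injective and twisted periodic, then tensoring with the bimodule resolution of $\La$ gives
\begin{equation}\label{eq:twist}
\Omega^pX\isom X_\alpha
\end{equation}
for every module $X$ without nonzero projective summands.

\section{Necessary conditions}\label{sec:necessary}

In this section $\La$ is a connected non-semisimple self-injective algebra such that $\La/J$ is separable. Separability is automatic for bound quiver algebras and over perfect fields. The algebra $\La^e$ is self-injective too. For $i\geq0$ we set
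\[
B_i\coloneqq\Omega^i_{\La^e}(\La).
\]
The bimodule $\La$ is indecomposable because $\La$ is connected, and it is not projective because $\La$ is not semisimple. Hence every $B_i$ is an indecomposable nonprojective bimodule. It is projective as a left module, since the bimodule resolution of $\La$ splits as a complex of left modules.

\subsection{Families of bimodules}

We first need a convenient inverse of $B_1$. Give $\Hom_\K(\La,\La)\isom\La\otimes_\K D\La$ the bimodule structure $(afb)(x)=af(bx)$. Left multiplication defines an exact sequence of bimodules
\begin{equation}\label{eq:sigma}
0\longrightarrow\La\longrightarrow\La\otimes_\K D\La\longrightarrow\Sigma\longrightarrow0.
\end{equation}
We write $\Sigma^i$ for the $i$-fold tensor power of $\Sigma$ over $\La$.

\begin{lemma}\label{lem:sigma}
The bimodule $\Sigma^i$ is free as a left module. For $j\geq i\geq 0$, the bimodule $B_j\otimes_\La\Sigma^i$ is the direct sum of $B_{j-i}$ and a projective bimodule.
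\end{lemma}

\begin{proof}
As a sequence of left modules, \eqref{eq:sigma} is split by $f\mapsto f(1)$, and its first two terms are free. By the Krull--Schmidt theorem $\Sigma$ is free as a left module, and hence so is $\Sigma^i$.

Let $W$ be a bimodule which is projective as a left module. Tensoring with \eqref{eq:sigma} gives an exact sequence
\[
0\longrightarrow W\longrightarrow W\otimes_\K D\La\longrightarrow W\otimes_\La\Sigma\longrightarrow0.
\]
Since $D\La$ is a projective right module, the middle term is a projective bimodule, and so it is also injective. Thus $W\otimes_\La\Sigma$ is the direct sum of $\Omega_{\La^e}^{-1}W$ and a projective bimodule. As a left module it is a direct sum of copies of $W$, so it is again projective. The claim follows by induction on $i$.
\end{proof}

For $r\geq1$ let $V_r$ be the set of $\La$-bimodule structures on the vector space $\K^r$. We record such a structure by the matrices through which a fixed basis of $\La^e$ acts. This makes $V_r$ a subset of an affine space over $\K$, and we give it the Zariski topology. Over any field this is a noetherian topological space.

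\begin{lemma}\label{lem:continuous}
Let $\Sigma^i$ have rank $s$ as a left module. Then there is a continuous map $\phi_i\colon V_r\to V_{rs}$ with $\phi_i(W)\isom W\otimes_\La\Sigma^i$ for all $W\in V_r$.
\end{lemma}

\begin{proof}
Choose a basis $y_1,\ldots,y_s$ of the left module $\Sigma^i$, and write $y_a\lambda=\sum_bc_{ab}(\lambda)y_b$ with $c_{ab}(\lambda)\in\La$. The basis identifies $W\otimes_\La\Sigma^i$ with $W^s$. The left action on $W^s$ is diagonal, and $\lambda$ acts on the right by the matrix $(c_{ab}(\lambda))$. Both actions depend linearly on the point $W\in V_r$.
\end{proof}

\begin{lemma}\label{lem:open}
Let $Q$ be a projective bimodule and let $r=\dim_\K\La+\dim_\K Q$. Then the set
\[
U(Q)\coloneqq\{W\in V_r\mid W\isom\La_\alpha\oplus Q\text{ for some }\alpha\in\Aut(\La)\}
\]
is open in $V_r$.
\end{lemma}

\begin{proof}
We claim that $W\in U(Q)$ if and only if there are a bimodule morphism $f\colon Q\to W$ and a vector $w\in W$ such that both linear maps
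\begin{equation}\label{eq:two maps}
Q\oplus\La\longrightarrow W,\qquad (q,\lambda)\mapsto f(q)+\lambda w\quad\text{and}\quad(q,\lambda)\mapsto f(q)+w\lambda
\end{equation}
are bijective. If $W=\La_\alpha\oplus Q$, take the inclusion of $Q$ and $w=1$. Conversely, suppose that $f$ and $w$ are given. Then $f$ is injective, and it splits because $Q$ is an injective bimodule. The quotient $W/f(Q)$ is free of rank one on each side, with the class $\bar w$ as a basis. So the rule $\bar w\lambda=\alpha(\lambda)\bar w$ defines an automorphism $\alpha$ of $\La$, and $W/f(Q)\isom\La_\alpha$. This proves the claim.

Write $Q=\bigoplus_a\epsilon_a\La^e$ with idempotents $\epsilon_a\in\La^e$. Every morphism $Q\to W$ sends $\epsilon_a$ to $w_a\epsilon_a$ for some vectors $w_a\in\K^r$, and every choice of vectors defines a morphism in this way. For fixed $w_a$ and $w$, the determinants of the maps \eqref{eq:two maps} are polynomial functions of $W\in V_r$. Hence $U(Q)$ is a union of open sets.
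\end{proof}

\subsection{Bounded Betti numbers}

The sizes of the bimodules $B_i$ are controlled by the simple modules. This is well known, see \cite{HAP}.

\begin{lemma}\label{lem:size}
For all $i\geq0$ we have $\dim_\K B_i\leq\beta_i(\La/J)\dim_\K\La^e$.
\end{lemma}

\begin{proof}
Let $P_\bullet$ be the minimal projective bimodule resolution of $\La$. Since $\La/J$ is separable, the radical of the bimodule $P_i$ is $JP_i+P_iJ$. It follows that $(\La/J)\otimes_\La P_\bullet$ is a minimal projective resolution of the right module $\La/J$. The top of its $i$-th term is $P_i/(JP_i+P_iJ)$. So the bimodule $P_i$ can be generated by $\beta_i(\La/J)$ elements, and so can its quotient $B_i$.
\end{proof}

We can now prove the key result of this section.

\begin{proposition}\label{prop:pigeonhole}
If the sequence $\beta_i(\La/J)$ does not tend to infinity, then $\La$ is twisted periodic.
\end{proposition}

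\begin{proof}
By Lemma \ref{lem:size} there are an integer $r$ and an infinite set $I$ of positive integers such that $\dim_\K B_i=r$ for all $i\in I$. After choosing bases, we regard these bimodules as points of $V_r$.

Let $i\in I$. By Lemma \ref{lem:sigma} we have $B_i\otimes_\La\Sigma^i\isom\La\oplus Q_i$ for a projective bimodule $Q_i$. By Lemmas \ref{lem:continuous} and \ref{lem:open}, the set
\[
U_i\coloneqq\phi_i^{-1}(U(Q_i))
\]
is an open neighbourhood of $B_i$ in $V_r$. Every subset of a noetherian space is quasi-compact, so finitely many of the sets $U_i$ cover $\{B_j\mid j\in I\}$. One of them, say $U_i$, therefore contains $B_j$ for infinitely many $j\in I$. Choose such a $j$ with $j>i$. Using Lemma \ref{lem:sigma} again, we find
\[
B_{j-i}\oplus Q'\isom B_j\otimes_\La\Sigma^i\isom\La_\alpha\oplus Q_i
\]
for some projective bimodule $Q'$ and some $\alpha\in\Aut(\La)$. Both $B_{j-i}$ and $\La_\alpha$ are indecomposable and nonprojective. Hence $B_{j-i}\isom\La_\alpha$ by the Krull--Schmidt theorem.
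\end{proof}

The link with cluster tilting is the theorem of Erdmann and Holm \cite{EH}. We recall their argument.

\begin{lemma}\label{lem:EH}
If $\La$ admits an $n$-cluster tilting module $M$, then every module has bounded Betti numbers.
\end{lemma}

\begin{proof}
On the stable category we have $\tau_n\isom\nu\Omega^{n+1}$, where the Nakayama functor $\nu$ is an autoequivalence of $\m\La$. By Proposition \ref{prop:iyama}(b), the functor $\tau_n$ permutes the indecomposable nonprojective summands of $M$. Since $\nu$ preserves length, the modules $\Omega^{(n+1)j}M$ with $j\geq 0$ have bounded length. So $M$ has bounded Betti numbers.

If the first two terms of a short exact sequence have bounded Betti numbers, then so does the third, by the long exact sequence for $\Ext^*_\La(-,\La/J)$. The claim now follows from Proposition \ref{prop:iyama}(a).
\end{proof}

\section{Sufficient conditions}\label{sec:sufficient}

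In this section $\La$ is an arbitrary algebra and $\cC\subseteq\m\La$ is an $n$-cluster tilting subcategory. We show that $\cC$ has an additive generator as soon as its objects have short resolutions by the summands of a single module. The vanishing of $\Ext^i_\La(\cC,\cC)$ enters through the following observation.

\begin{lemma}\label{lem:split}
Let $f\colon Z\to Y$ be a morphism in the derived category of an abelian category. Assume that
\begin{enumerate}[label=(\roman*)]
\item $H^i(Z)=0$ for $i<0$ and for $i\geq n$,
\item $H^i(Y)=0$ for $i<0$ and for $0<i<n$,
\item $H^0(f)$ is an isomorphism.
\end{enumerate}
Then $H^0(Z)$ is a direct summand of $Z$.
\end{lemma}

\begin{proof}
By (i) the morphism $f$ factors through $t_{\leq n-1}Y$, which is isomorphic to $H^0(Y)$ by (ii). The composition $H^0(Z)\isom t_{\leq0}Z\to Z\to H^0(Y)$ equals $H^0(f)$, so it is invertible by (iii).
\end{proof}

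Let $\Mod\cC$ be the abelian category of contravariant $\K$-linear functors from $\cC$ to vector spaces. For a module $Y$ we set
\[
h(Y)\coloneqq\Hom_\La(-,Y)|_\cC,\qquad e^i(Y)\coloneqq\Ext^i_\La(-,Y)|_\cC.
\]
For $C\in\cC$ the functor $h(C)$ is projective. Thick subcategories in this section are taken in the derived category of $\Mod\cC$.

\begin{lemma}\label{lem:thick}
Let $N\in\cC$ and let $X\in\cC$ be indecomposable. If $h(X)\in\thick(h(N))$, then $X\in\add(N)$.
\end{lemma}

\begin{proof}
Let $S$ be the simple top of $h(X)$. Suppose that $X\notin\add(N)$. Then $S(N)=0$, so there are no nonzero morphisms from $h(N)$ to any shift of $S$. The same then holds for every object of $\thick(h(N))$. This contradicts the existence of the surjection $h(X)\to S$.
\end{proof}

Fix a module $M$. Choose $\cC$-resolutions of the modules $\Omega^{-i}M$ for $0\leq i\leq n-1$. Let $N(M)\in\cC$ be the direct sum of $D\La$ and all terms of these finitely many resolutions, and put $\cT\coloneqq\thick(h(N(M)))$.

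\begin{lemma}\label{lem:ext}
For $M'\in\add(M)$ and $0\leq i\leq n-1$ we have $e^i(M')\in\cT$.
\end{lemma}

\begin{proof}
Since $\cT$ is thick, we may assume that $M'=M$. By Proposition \ref{prop:iyama}(a) we have $h(\Omega^{-i}M)\in\cT$ for $0\leq i\leq n-1$. This settles the case $i=0$. For $i\geq1$, let $I$ be the injective hull of $\Omega^{-(i-1)}M$. Then the sequence
\[
0\longrightarrow h(\Omega^{-(i-1)}M)\longrightarrow h(I)\longrightarrow h(\Omega^{-i}M)\longrightarrow e^i(M)\longrightarrow0
\]
is exact. Its first three terms lie in $\cT$, and hence so does the last.
\end{proof}

\begin{proposition}\label{prop:retract}
Let $X\in\cC$, and assume that there is an exact sequence
\[
0\longrightarrow M_{n-1}\longrightarrow\cdots\longrightarrow M_1\longrightarrow M_0\longrightarrow X\longrightarrow0
\]
with all $M_j\in\add(M)$. Then $X\in\add(N(M))$.
\end{proposition}

\begin{proof}
Take a Cartan--Eilenberg injective resolution of the complex $M_{n-1}\to\cdots\to M_0$, where $M_j$ sits in degree $-j$. Its $j$-th column $I_j^\bullet$ is an injective resolution of $M_j$. Its total complex is a bounded below complex of injective modules which is quasi-isomorphic to $X$. Let $Y$ be the result of applying $h$ to this total complex. Then $H^i(Y)=0$ for $i<0$ and $H^i(Y)\isom e^i(X)$ for $i\geq0$. As $X\in\cC$, the complex $Y$ satisfies condition (ii) of Lemma \ref{lem:split}, and $H^0(Y)\isom h(X)$.

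Truncation is functorial, so the columns $t_{\leq n-1}h(I_j^\bullet)$ form a double subcomplex. Let $Z\subseteq Y$ be its total complex. The column filtrations give the following.
\begin{enumerate}[label=(\arabic*)]
\item The complex $Z$ is an iterated extension of shifts of the functors $e^i(M_j)$ with $0\leq i\leq n-1$. So $Z\in\cT$ by Lemma \ref{lem:ext}.
\item The $j$-th column of $Z$ contributes cohomology only in degrees at most $n-1-j$. So $H^i(Z)=0$ for $i\geq n$.
\item The $j$-th column of $Y/Z$ contributes cohomology only in degrees at least $n-j$, and $n-j\geq1$. So $H^i(Z)\to H^i(Y)$ is an isomorphism for all $i\leq0$.
\end{enumerate}
By (2) and (3), Lemma \ref{lem:split} applies to the inclusion $Z\to Y$. Hence $h(X)$ is a direct summand of $Z$, and $h(X)\in\cT$ by (1). Now apply Lemma \ref{lem:thick} to each indecomposable summand of $X$.
\end{proof}

\section{Main results and applications}\label{sec:main}

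\subsection{Twisted periodicity}

We first collect the results of Section \ref{sec:necessary}.

\begin{theorem}\label{thm:periodic}
Let $\La$ be a connected non-semisimple self-injective algebra such that $\La/J$ is separable. The following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item $\La$ is twisted periodic.
\item Every simple module is periodic.
\item Every module has bounded Betti numbers.
\item The Betti numbers of $\La/J$ do not tend to infinity.
\end{enumerate}
These conditions hold if $\La$ admits an $n$-cluster tilting module for some $n\geq2$.
\end{theorem}

\begin{proof}
No simple module is projective, and twisting by an automorphism permutes the simple modules. So (a) implies (b) by \eqref{eq:twist}. The horseshoe lemma and induction on the length show that (b) implies (c). Clearly (c) implies (d), and (d) implies (a) by Proposition \ref{prop:pigeonhole}. The last assertion is Lemma \ref{lem:EH}.
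\end{proof}

\begin{remark}
Enomoto \cite{ENO} constructs a twisted periodic algebra $E$ with a nonperiodic module $X$. Thus twisted periodicity in (a) cannot be replaced by periodicity, and (b) cannot be extended to all indecomposable nonprojective modules.

Self-injectivity is needed as well. Over the one-point extension of $E$ by $X$, all simple modules have bounded Betti numbers. However, the new simple module has syzygy $X$, so its resolution is not eventually periodic.
\end{remark}

Although individual modules need not be periodic, those without self-extensions are, and they have a common period.

\begin{corollary}\label{cor:rigid}
Let $\K$ be algebraically closed and let $\La$ satisfy the conditions of Theorem \ref{thm:periodic}. Then there is $q\geq1$ such that $\Omega^qX\isom X$ for every module $X$ with $\Ext^1_\La(X,X)=0$ and without nonzero projective summands. In particular, a module $X$ with $\Ext^1_\La(X,X)=0=\Ext^q_\La(X,X)$ is projective.
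\end{corollary}

\begin{proof}
Let $p$ and $\alpha$ be as in \eqref{eq:twist}. The algebraic group $\Aut(\La)$ has finitely many components, so some power $\alpha^r$ with $r\geq 1$ lies in its identity component $G$. Set $q=pr$.

The map $g\mapsto X_g$ is a morphism from $G$ to a module variety. Each $X_g$ has no self-extensions, so its isomorphism class is open in that variety by Voigt's lemma. Since $G$ is connected, we get $X_g\isom X$ for all $g\in G$. Hence $\Omega^qX\isom X_{\alpha^r}\isom X$. It follows that $\Ext^q_\La(X,X)$ is the stable endomorphism ring of $X$, which is nonzero if $X\neq0$.
\end{proof}

Theorem \ref{thm:periodic} also proves the finite generation conjecture of Etingof and Ostrik \cite{EO} for Hopf algebras of complexity one.

\begin{corollary}\label{cor:hopf}
Let $H$ be a non-semisimple finite-dimensional Hopf algebra over an algebraically closed field $\K$. Assume that the Betti numbers of the trivial module $\K$ do not tend to infinity. Then $\K$ is periodic. Moreover, the algebra $\Ext^*_H(\K,\K)$ is finitely generated, and $\Ext^*_H(\K,X)$ is a finitely generated module over it for every $X\in\m H$.
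\end{corollary}

\begin{proof}
The algebra $H$ is self-injective, and the block containing $\K$ is not semisimple. For every module $S$, the syzygy $\Omega^iS$ is a direct summand of $\Omega^i(\K)\otimes_\K S$. So this block satisfies condition (d) of Theorem \ref{thm:periodic}, and $\Omega^p(\K)\isom\K$ for some $p\geq1$.

Let $u\in\Ext^p_H(\K,\K)$ be the class of such an isomorphism. Multiplication by $u$ gives a bijection $\Ext^i_H(\K,X)\to\Ext^{i+p}_H(\K,X)$ for every $i\geq1$. Thus $\Ext^*_H(\K,X)$ is finitely generated over $\K[u]$ for every $X$, including $X=\K$.
\end{proof}

\subsection{Additive generators}

We return to an arbitrary algebra $\La$.

\begin{theorem}\label{thm:finite}
Let $\cC\subseteq\m\La$ be an $n$-cluster tilting subcategory. The following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item $\cC$ has an additive generator.
\item $\repdim\La\leq n+1$.
\item There is a module $M$ such that every $X\in\cC$ has an exact sequence $0\to M_{n-1}\to\cdots\to M_0\to X\to0$ with all $M_j\in\add(M)$.
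\end{enumerate}
If $M$ is as in {\upshape(c)}, then $\cC=\add(N(M))$.
\end{theorem}

\begin{proof}
Condition (a) implies (b) by Proposition \ref{prop:iyama}(c), and (b) implies (c) by Lemma \ref{lem:auslander}. If (c) holds, then $\cC=\add(N(M))$ by Proposition \ref{prop:retract}.
\end{proof}

\begin{corollary}\label{cor:classes}
Every $n$-cluster tilting subcategory of $\m\La$ has an additive generator in each of the following cases.
\begin{enumerate}[label=(\alph*)]
\item $\La$ admits an $m$-cluster tilting module for some $m\leq n$.
\item $J^n=0$, or $\La$ is self-injective and $J^{n+1}=0$.
\item $\La$ is a monomial algebra and $n\geq3$.
\item $\repdim\La\leq3$, for instance if $\La$ is special biserial.
\end{enumerate}
\end{corollary}

\begin{proof}
\begin{enumerate}[label=(\alph*)]
\item Here $\repdim\La\leq m+1\leq n+1$.

\item Let $M=\La\oplus\bigoplus_{i=1}^{n}\La/J^i$. If $XJ^i=0$ with $1\leq i\leq n$, then the projective cover of $X$ over $\La/J^i$ lies in $\add(M)$, and its kernel is annihilated by $J^{i-1}$. By induction, every module annihilated by $J^n$ has a sequence as in Theorem \ref{thm:finite}(c). This settles the first case. In the second case $J^n$ lies in the socle of $\La$, so it annihilates every indecomposable nonprojective module.

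\item Over a monomial algebra, every second syzygy is a direct sum of right ideals generated by single paths \cite{ZH}. Let $M$ be the direct sum of these finitely many ideals, including those generated by the trivial paths. Then the sequence $0\to\Omega^2X\to P_1\to P_0\to X\to0$ verifies Theorem \ref{thm:finite}(c).

\item This follows from Theorem \ref{thm:finite}, since $n\geq 2$. Special biserial algebras have representation dimension at most three by \cite{EHIS}.\qedhere
\end{enumerate}
\end{proof}

By (b), for any given algebra, an $n$-cluster tilting subcategory without an additive generator can exist for only finitely many $n$. Combining (b) with Theorem \ref{thm:periodic}, we also see that an algebra as in that theorem with $J^{n+1}=0$ is twisted periodic as soon as it has an $n$-cluster tilting subcategory.

\subsection{Comparing two \texorpdfstring{$n$}{n}-cluster tilting modules}

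Our last result applies Lemma \ref{lem:split} to complexes of bimodules.

\begin{theorem}\label{thm:separable}
Let $M$ and $N$ be $n$-cluster tilting $\La$-modules. Set $\Ga=\End_\La(M)$ and $\Ga'=\End_\La(N)$, and consider the $\Ga'$-$\Ga$-bimodule $X=\Hom_\La(M,N)$ and the functor $F=-\Ltens_{\Ga'}X\colon\Db(\Ga')\to\Db(\Ga)$.
\begin{enumerate}[label=(\alph*)]
\item In the derived categories of bimodules, $\Ga'$ is a direct summand of $\RHom_\Ga(X,X)$, and $\Ga$ is a direct summand of $\RHom_{\Ga'^{\op}}(X,X)$.
\item There are triangle functors $G,G'\colon\Db(\Ga)\to\Db(\Ga')$ such that the identity functor of $\Db(\Ga')$ is a direct summand of $GF$, and the identity functor of $\Db(\Ga)$ is a direct summand of $FG'$.
\item We have $\thick(X)=\Db(\Ga)$, and likewise $\thick(X)=\Db(\Ga'^{\op})$.
\item The algebra $\Ga$ is derived equivalent to a dg algebra $A$ with $H^0(A)\isom\Ga'$, whose other cohomology lies in degrees $2,\ldots,n-1$.
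\end{enumerate}
\end{theorem}

\begin{proof}
\begin{enumerate}[label=(\alph*)]
\item Since $\La\in\add(M)$, the left $\Ga$-module $M$ is projective, and evaluation gives an isomorphism $X\otimes_\Ga M\isom N$. Let $P\to X$ be a projective resolution of $\Ga'$-$\Ga$-bimodules, and let $N\to I$ be an injective resolution of $\Ga'$-$\La$-bimodules. The exact functor $-\otimes_\Ga M$ induces a morphism of complexes of $\Ga'$-bimodules
\[
f\colon\Hom_\Ga(P,X)\longrightarrow\Hom_\La(P\otimes_\Ga M,I).
\]
Its source is $\RHom_\Ga(X,X)$ and its target is $\RHom_\La(N,N)$.

By Proposition \ref{prop:iyama}(a), the $\Ga$-module $X$ has projective dimension at most $n-1$. So the source has cohomology only in degrees $0,\ldots,n-1$. The target has no cohomology in negative degrees or in degrees $1,\ldots,n-1$. The map $H^0(f)\colon\End_\Ga(X)\to\End_\La(N)=\Ga'$ is an isomorphism, because $\Hom_\La(M,-)$ is fully faithful. Lemma \ref{lem:split} now gives the first assertion. The second follows by applying the first to the $n$-cluster tilting $\La^{\op}$-modules $DN$ and $DM$.

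\item Both $\Ga$ and $\Ga'$ have finite global dimension. Hence $X^*=\RHom_\Ga(X,\Ga)$ and ${}^*X=\RHom_{\Ga'^{\op}}(X,\Ga')$ are bounded complexes of bimodules, and
\[
\RHom_\Ga(X,X)\isom X\Ltens_\Ga X^*,\qquad\RHom_{\Ga'^{\op}}(X,X)\isom{}^*X\Ltens_{\Ga'}X.
\]
By (a) we may take $G=-\Ltens_\Ga X^*$ and $G'=-\Ltens_\Ga{}^*X$.

\item We have $G'(\Ga)\in\Db(\Ga')=\thick(\Ga')$, so $FG'(\Ga)\in\thick(X)$. By (b) the module $\Ga$ is a direct summand of $FG'(\Ga)$. Therefore $\thick(X)=\Db(\Ga)$. The other equality is dual.

\item By (c) and Keller's theorem \cite{KEL}, the algebra $\Ga$ is derived equivalent to the dg endomorphism algebra $A$ of a projective resolution of the $\Ga$-module $X$. In view of the proof of (a), it remains to show that $\Ext^1_\Ga(X,X)=0$. Let $M_0\to N$ be a right $\add(M)$-approximation, with kernel $K$. Then $\Ext^1_\Ga(X,X)$ is the cokernel of $\Hom_\La(M_0,N)\to\Hom_\La(K,N)$. This cokernel embeds in $\Ext^1_\La(N,N)=0$.\qedhere
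\end{enumerate}
\end{proof}

For $n=2$, part (d) recovers Iyama's derived equivalence. For general $n$, the bimodule $X$ is tilting exactly when $\Ext^i_\Ga(X,X)=0$ for $2\leq i\leq n-1$. Even when these groups do not vanish, part (b) lets us transfer information between the two algebras. We finish with an instance of this.

\begin{corollary}
The dimension of $\Db(\End_\La(M))$ in the sense of Rouquier \cite{ROU2} is the same for all $n$-cluster tilting $\La$-modules $M$.
\end{corollary}

\begin{proof}
We use the notation of Theorem \ref{thm:separable}. Suppose that an object $T$ generates $\Db(\Ga)$ in $r$ steps. Every $Y\in\Db(\Ga')$ is a direct summand of $G(FY)$, so $G(T)$ generates $\Db(\Ga')$ in $r$ steps. The converse follows by exchanging $M$ and $N$.
\end{proof}

\end{document}
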